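\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{define}[theorem]{Definition}
\newtheorem*{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\w}{\mathbf{w}}

\title[Knots with the same finite type invariants]{Knots and 3-manifolds with the same finite type invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study knots in closed 3-manifolds that contain a non-separating 2-sphere. We construct arbitrarily large families of knots with different exteriors that are $C_k$-equivalent for every $k$. No finite type invariant, with values in any abelian group, tells them apart. This disproves a conjecture of Habiro. By surgery we obtain distinct lens spaces, and distinct aspherical $\Q$-homology 3-spheres, that are $Y_k$-equivalent for every $k$.

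\medskip
\noindent{\bf Mathematics Subject Classification (2020).} 57K16, 57K10, 57K31, 20F36.
\end{abstract}

\maketitle

\section{Introduction}
The finite type invariants of Vassiliev \cite{vasi} determine the Jones, HOMFLY and Kauffman polynomials \cite{bn}, and they can be defined for links in every oriented 3-manifold. The central problem about them is whether they separate links. Habiro \cite{habiro} gave the problem a geometric form. He introduced a sequence of finer and finer relations on links, the $C_k$-equivalences, such that $C_k$-equivalent links have the same invariants of order less than $k$. He conjectured that two links in a compact oriented 3-manifold which are $C_k$-equivalent for every $k$ must be isotopic \cite[Section 3]{habiro}. For 3-manifolds the same role is played by the $Y_k$-equivalences of Goussarov and Habiro \cite{gous, habiro}, and there is a parallel separation problem.

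In this paper we show that Habiro's conjecture is false, and that the $Y_k$-equivalences do not separate closed 3-manifolds. One step, the proof of Theorem \ref{iteration}, is arranged in parallel with Kalfagianni's construction of Kauffman power series invariants \cite{ka11}. There one proceeds one order at a time, and the obstruction at each order is the integral of a singular link invariant along a homotopy. On closed homotopies this integral is a homomorphism defined on centralizers. Passing to an iterate or a cover multiplies it by an integer, and in the cover a Seifert fibration is used to show that it vanishes. In \cite{ka11} the integer is then cancelled by assuming that the coefficients are torsion free. We apply a group-theoretic argument of similar shape to the problem of comparing two given knots. Our main ingredient is a supply of knots for which it can be run in \emph{two covers of coprime degrees}. The obstruction then vanishes with no hypothesis on the coefficients.

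\begin{define}
Let $M$ be an oriented 3-manifold and let $F$ be an isotopy invariant of oriented knots in $M$, with values in an abelian group $\mathbb A$. Extend $F$ to knots with transverse double points by the rule $F(K_\times)=F(K_+)-F(K_-)$. We say that $F$ has \emph{order less than $k$} if it vanishes on all knots with $k$ double points. It is of \emph{finite type} if this holds for some $k$.
\end{define}

\begin{define}
A \emph{$C_k$-move} on a link is a surgery along a strict tree clasper with $k+1$ disk-leaves. Thus a $C_1$-move is a crossing change. A \emph{$Y_k$-move} on a compact oriented 3-manifold is a surgery along a tree clasper with $k$ trivalent vertices \cite{habiro, ggp}. These moves generate the relations of \emph{$C_k$-equivalence} and \emph{$Y_k$-equivalence}. We speak of \emph{$C_\infty$-equivalence} (resp. \emph{$Y_\infty$-equivalence}) when the relation holds for all $k\geq 1$.
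\end{define}

Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a closed, connected, oriented 3-manifold that contains a non-separating 2-sphere. For every $q$ there are $q$ knots in $M$ that are pairwise $C_\infty$-equivalent and have pairwise non-homeomorphic exteriors. Every finite type invariant, with values in any abelian group, takes the same value on all of them. The knots may be chosen to be null-homotopic.
\end{theorem}

The examples are explicit. Write $S^1=\R/\Z$, and consider in $S^1\times S^2$ the product of $S^1$ with the equator. For coprime integers $n\geq 2$ and $j$, let $T(n,j)$ be the oriented simple closed curve on this torus that runs $n$ times along $S^1$ and $j$ times along the equator. We give it the framing tangent to the torus. Theorem \ref{main} will be deduced from the next result.

\begin{theorem}\label{main2}
Let $n=rs\geq 2$, where $r,s$ are coprime positive integers. Let $j$ be prime to $n$, and suppose that
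$$j'\equiv j \pmod{2s} \qquad\text{and}\qquad j'\equiv -j\pmod{2r}.$$
Then $T(n,j)$ and $T(n,j')$ are $C_\infty$-equivalent and have the same finite type invariants. If $r,s\geq 3$, their exteriors are not homeomorphic.
\end{theorem}

The smallest pair with $r,s\geq3$ is $T(12,1)$, $T(12,7)$. The equivalences that we construct respect the framings, and so they survive Dehn surgery.

\begin{theorem}\label{main3}
For every $q$ there are
\begin{enumerate}
\item $q$ pairwise non-homeomorphic lens spaces that are $Y_\infty$-equivalent;
\item $q$ aspherical $\Q$-homology 3-spheres, with pairwise non-isomorphic fundamental groups, that are $Y_\infty$-equivalent.
\end{enumerate}
The members of each family have the same finite type invariants in the sense of Goussarov and Habiro, with values in any abelian group. For example, $L(144,13)$ and $L(144,85)$ are $Y_\infty$-equivalent.
\end{theorem}

These results do not decide the separation problem for knots in $S^3$, nor for $\Z$-homology 3-spheres (see \cite[Chapters 2 and 10]{ohtsuki}). Our examples have Seifert fibered pieces with two exceptional fibers of the same order, and the argument for knots needs a non-separating sphere. This leaves the following.

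\begin{question}
Are $C_\infty$-equivalent knots in a closed irreducible 3-manifold isotopic? Are $Y_\infty$-equivalent closed hyperbolic 3-manifolds homeomorphic?
\end{question}

The study of finite type invariants by integration along homotopies goes back to Lin \cite{lin}, Kalfagianni \cite{ka98}, and Kirk and Livingston \cite{kl}. The results closest to Theorem \ref{main} are due to Eisermann. In \cite{ei1} he used torsion in the braid groups of the sphere to find knots in $S^1\times S^2$ that have the same \emph{rational} finite type invariants. His knots are distinguished by finite type invariants with values in $\Z/2$, so they are not $C_\infty$-equivalent. We owe to that paper the idea of looking at spherical braids of finite order. In \cite{ei2} he found knots that are not separated by finite type invariants in Whitehead manifolds, which are not compact. We know of no earlier example in a compact 3-manifold that works for all coefficients.

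For 3-manifolds, Bar-Natan and Lawrence \cite{bl} showed that the LMO invariant does not separate lens spaces. This too is a statement about rational invariants, and to our knowledge no pair of distinct $Y_\infty$-equivalent manifolds was known. See \cite{mass} for a survey of these relations. The device of comparing a periodic surface map with its powers was used by Hempel \cite{hempel} to produce 3-manifold groups with the same finite quotients.

Here is the plan of the paper. In Section 2 we express the comparison of two closed braids as a sequence of obstructions, and we prove a vanishing theorem for them (Theorem \ref{iteration}). In Section 3 we verify the hypotheses of that theorem for the braids given by rotations of the sphere. In Section 4 we prove Theorems \ref{main}, \ref{main2} and \ref{main3}. All manifolds and knots are smooth and oriented.

\section{Framed braids and integration along homotopies}
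For a group $G$ we write $\gamma_1G=G$ and $\gamma_{k+1}G=[G,\gamma_kG]$. The pure braid group of a disc $D$ on $n$ strands is denoted by $PB_n$.

\subsection{Commutator moves}
\begin{define}\label{move}
Suppose that a knot $K\subset M$ meets a ball $I\times D$ in the trivial braid on $n$ strands, with any orientations of the strands. Replacing this braid by an element of $\gamma_kPB_n$ is called a \emph{$k$-commutator move}. For framed knots we require that, before and after the move, the strands carry the constant framing given by a trivialization of the tangent bundle of $D$.
\end{define}

We will use three facts from the theory of claspers \cite{habiro}; see also \cite{ggp, mass}.
\begin{enumerate}
\item[(C1)] A braid in $\gamma_kPB_n$ is $C_k$-equivalent, as a string link in $I\times D$, to the trivial braid. Indeed, string links modulo $C_k$-equivalence form a group, in which the classes of $C_l$-trivial string links, $1\leq l\leq k$, form a central series \cite[Section 5]{habiro}.
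\item[(C2)] For $k\geq 1$, a $C_{k+1}$-move on a link or string link changes its exterior by a $Y_k$-move. A $Y_k$-move induces an isomorphism on $H_1$ that is compatible with the inclusion of the boundary.
\item[(C3)] Closed 3-manifolds that are $Y_k$-equivalent have the same Goussarov--Habiro invariants of degree less than $k$.
\end{enumerate}

The first part of the next lemma is due to Stanford \cite{stanford}. We include the argument, to make it clear that it is valid in every 3-manifold and for all coefficients.

\begin{lemma}\label{moves}
Let $K'\subset M$ be obtained from $K$ by a $k$-commutator move.
\begin{enumerate}
\item We have $F(K)=F(K')$ for every invariant $F$ of order less than $k$.
\item The knots $K$ and $K'$ are $C_k$-equivalent.
\item Suppose that the knots are framed and $k\geq 2$. Then Dehn surgeries on $K$ and $K'$, with the same coefficient relative to the framings, give $Y_{k-1}$-equivalent manifolds.
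\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\in\gamma_kPB_n$ be the inserted braid and let $J$ be the augmentation ideal of $\Z[PB_n]$. Then $p-1\in J^k$, so $p-1$ is an integral combination of products $(g_1-1)\cdots(g_k-1)$ with $g_i\in PB_n$. A pure braid can be made trivial by crossing changes. Hence each $g_i-1$ is a signed sum of differences $\beta_+-\beta_-$, where $\beta_\times$ is a singular pure braid with one double point. It follows that $F(K')-F(K)$ is an integral combination of values of $F$ on knots with $k$ double points. This proves (1).

Part (2) follows from (C1). By (C2), the $C_k$-moves in $I\times D$ that turn the trivial braid into $p$ change the exterior by $Y_{k-1}$-moves. They carry meridians to meridians. They also preserve the first homology of the string link exterior, and hence the linking number of each strand with its push-off. So they carry the constant framing to the constant framing. Filling along corresponding slopes gives (3).
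\end{proof}

\subsection{Framed braids in the sphere}\label{braids}
Let $\mathcal C$ be the space of unordered $n$-tuples of unit tangent vectors to $S^2$ with distinct base points. For $i\in\Z/n$, let $e_i$ be the unit vector that points east and is based on the equator at longitude $2\pi i/n$. Set
$$C_0=\{e_i\ |\ i\in \Z/n\}\qquad\text{and}\qquad \Gamma=\pi_1(\mathcal C,C_0).$$
A loop in $\mathcal C$ permutes the $e_i$. We compose loops in the order that makes the resulting map from $\Gamma$ to the permutation group of $\Z/n$ a homomorphism. Let $P$ be its kernel.

The graph of a loop representing $a\in\Gamma$ is a framed oriented link $\widehat a\subset S^1\times S^2$, the \emph{closure} of $a$. Conjugate elements are represented by freely homotopic loops, so their closures are isotopic as framed oriented links.

Let $D$ be the complement of a small open disc about the south pole. By general position, every element of $P$ is represented by a loop of configurations in $D$. Trivialize the tangent bundle of $D$ so that all the $e_i$ correspond to the same vector. We obtain a surjection $PB_n\times\Z^n\to P$, where $\Z^n$ records the twisting of the framings. For $k\geq2$ it maps $\gamma_kPB_n\times\{0\}$ onto $\gamma_kP$. This proves the following.

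\begin{lemma}\label{closure}
If $a\in\Gamma$ and $x\in\gamma_kP$ with $k\geq 2$, then $\widehat{xa}$ is obtained from $\widehat a$, up to framed isotopy, by a $k$-commutator move. \qed
\end{lemma}

\subsection{Integrals of singular knot invariants}\label{integrals}
Suppose that $\widehat a$ is a knot and that $x\in\gamma_kP$. Changing crossings of $x$ gives a homotopy $\Phi$ from $\widehat a$ to $\widehat{xa}$. It passes through singular knots $\phi_1,\dots,\phi_l$, with signs $\epsilon_i=\pm1$ recording the direction of the crossing changes. As in \cite{ka11}, an invariant $F$ has an integral along $\Phi$:
$$X_\Phi=\sum_{i=1}^l\epsilon_iF(\phi_i)=F(\widehat{xa})-F(\widehat a).$$
If $F$ has order less than $k+1$, then this integral is additive in $x$ and vanishes for $x\in\gamma_{k+1}P$. This follows from the proof of Lemma \ref{moves} and the identity $xy-1=(x-1)+(y-1)+(x-1)(y-1)$. Thus the class of $x$ in $\gamma_kP/\gamma_{k+1}P$ determines the integrals of all such invariants at once, and we will work directly with this class.

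We call two elements of $\Gamma$ \emph{$P$-conjugate} if they are conjugate by an element of $P$. Note that the closure of $a^m$ is the preimage of $\widehat a$ in the $m$-fold cyclic cover of $S^1\times S^2$. The main result of this section says that two braids which agree in two covers of coprime degrees agree to all orders. Its proof uses nothing special about $\Gamma$ and $P$.

\begin{theorem}\label{iteration}
Let $P$ be a normal subgroup of a group $\Gamma$, and let $a,b\in\Gamma$ satisfy $ba^{-1}\in P$. Suppose that there are coprime positive integers $r,s$ such that $b^r$ is $P$-conjugate to $a^r$ and $b^s$ is $P$-conjugate to $a^s$. Then for every $k\geq 1$ there is $x\in\gamma_kP$ such that $b$ is $P$-conjugate to $xa$.
\end{theorem}

\subsection{Beginning the proof of Theorem \ref{iteration}}
We use induction on $k$. The case $k=1$ is part of the hypothesis. Suppose that the conclusion holds for $k$. The hypotheses are unaffected if we replace $b$ by a $P$-conjugate, so we may assume that $b=xa$ with $x\in\gamma_kP$.

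For the rest of the section we work in $\Gamma/\gamma_{k+1}P$, keeping the names $a,b,x$. Set
$$N=P/\gamma_{k+1}P\qquad\text{and}\qquad A=\gamma_kP/\gamma_{k+1}P.$$
Then $\gamma_{k+1}N=1$, and $A$ is central in $N$. We have to show that $b=uau^{-1}$ for some $u\in N$.

Let $\theta$ be the automorphism $u\mapsto aua^{-1}$ of $N$. It preserves $A$. For $m\geq 1$ define
$$\psi_m(u)=ua^mu^{-1}a^{-m}=u\,\theta^m(u)^{-1},\qquad Z_m=\{u\in N\ |\ \psi_m(u)\in A\}.$$
Then $Z_m$ is the preimage of the centralizer of $a^m$ in $N/A$. It is a $\theta$-invariant subgroup that contains $A$.

In the setting of \S\ref{integrals}, an element $u\in Z_1$ gives a \emph{closed} homotopy of $\widehat a$: first insert the commutator of $u$ and $a$ by crossing changes, and then return to $\widehat a$ by the isotopy that undoes the conjugation. The integrals around this loop are recorded by $\psi_1(u)$. The next lemma is thus the counterpart of the homomorphism on closed homotopies in \cite[Section 2]{ka11}.

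\begin{lemma}\label{periods}
The map $\psi_m:Z_m\to A$ is a homomorphism, and it commutes with $\theta$. In the abelian group
$$Q=A/\psi_1(Z_1)$$
we have $[\theta(y)]=[y]$ for all $y\in A$. If $[x]=0$ in $Q$, then $b=uau^{-1}$ for some $u\in N$.
\end{lemma}

\begin{proof}
For $u,v\in Z_m$ the element $\psi_m(v)$ is central in $N$. Hence
$$\psi_m(uv)=u\,\psi_m(v)\,\theta^m(u)^{-1}=\psi_m(u)\psi_m(v).$$
The equality $\psi_m\theta=\theta\psi_m$ is clear from the definition. If $y\in A$, then $y\in Z_1$ and $y\,\theta(y)^{-1}=\psi_1(y)$, so $[\theta(y)]=[y]$. Finally, if $x=\psi_1(u)$, then $b=\psi_1(u)a=uau^{-1}$.
\end{proof}

We write $Q$ additively. The class $[x]\in Q$ is the obstruction at order $k$: it is the integral along a homotopy, taken modulo the integrals around the closed homotopies above.

\subsection{Integrating in a cover}
A closed homotopy in the $m$-fold cover need not come from one downstairs. The next lemma lets us correct this by averaging, at the cost of a power of $m$. It is a form of a standard argument on automorphisms of finite order of nilpotent groups; compare \cite{khukhro}.

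\begin{lemma}\label{average}
Let $H$ be a group with $\gamma_{k+1}H=1$, and let $\theta$ be an automorphism of $H$ with $\theta^m=1$. Let $\chi$ be a homomorphism from $H$ to an abelian group. Suppose that $\chi\circ\theta=\chi$, and that $\chi$ vanishes on the elements fixed by $\theta$. Then $m^k\chi=0$.
\end{lemma}

\begin{proof}
For $h\in H$ set $\nu(h)=h\,\theta(h)\cdots\theta^{m-1}(h)$. Then $\chi(\nu(h))=m\chi(h)$.

Suppose that $\theta(h)\equiv h$ modulo $\gamma_iH$. In $H/\gamma_{i+1}H$ all the elements $\theta^l(h)$ differ from $h$ by central elements, so they commute with each other. Since $\theta$ permutes them cyclically, $\theta(\nu(h))\equiv\nu(h)$ modulo $\gamma_{i+1}H$.

Every $h$ satisfies the assumption of the last paragraph with $i=1$. So the element $\nu^k(h)$, obtained by applying $\nu$ to $h$ a total of $k$ times, is fixed by $\theta$. We conclude that $m^k\chi(h)=\chi(\nu^k(h))=0$.
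\end{proof}

\begin{lemma}\label{cover}
If $b^m=wa^mw^{-1}$ for some $w\in N$, then $m^{k+1}[x]=0$ in $Q$.
\end{lemma}

\begin{proof}
Define $\chi:Z_m\to Q$ by $\chi(u)=[\psi_m(u)]$. By Lemma \ref{periods}, $\chi$ is a homomorphism and $\chi\circ\theta=\chi$. For every $y\in A$ we have
\begin{equation}\label{power}
(ya)^m=y\,\theta(y)\cdots\theta^{m-1}(y)\,a^m,
\end{equation}
and the class of $y\,\theta(y)\cdots\theta^{m-1}(y)$ in $Q$ is $m[y]$.

Apply (\ref{power}) with $y=x$. Since $(xa)^m=wa^mw^{-1}$, we find that $w\in Z_m$ and
\begin{equation}\label{multiple}
\chi(w)=m[x].
\end{equation}
Next let $u\in Z_1$, and apply (\ref{power}) with $y=\psi_1(u)$. Since $(ya)^m=ua^mu^{-1}$, we find that $u\in Z_m$ and $\chi(u)=m[\psi_1(u)]=0$.

In particular $\chi$ vanishes on $A\subset Z_1$, and so it descends to $H=Z_m/A$. We have $\gamma_{k+1}H=1$. The automorphism of $H$ induced by $\theta$ satisfies $\theta^m=1$, and its fixed subgroup is $Z_1/A$, on which $\chi$ vanishes. Lemma \ref{average} gives $m^k\chi(w)=0$. The claim now follows from (\ref{multiple}).
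\end{proof}

\subsection{The completion of the proof of Theorem \ref{iteration}}
Lemma \ref{cover} applies with $m=r$ and with $m=s$. So $[x]$ is annihilated by the coprime integers $r^{k+1}$ and $s^{k+1}$, and therefore $[x]=0$. By Lemma \ref{periods}, $b$ is conjugate to $a$ by an element of $N$. Back in $\Gamma$, this says that a $P$-conjugate of $b$ lies in $(\gamma_{k+1}P)\,a$. This completes the induction. \qed

\section{Braids defined by rotations}
We return to the groups $\Gamma$ and $P$ of \S\ref{braids}. For $\w\in S^2$, let $R_\w(t)$ be the rotation through the angle $t$ about the oriented axis $\w$. Let $\z$ be the north pole, and let $\alpha\in\Gamma$ be the class of the loop
$$t\longmapsto R_\z(2\pi t/n)\,C_0,\qquad 0\leq t\leq 1.$$
The permutation of $\alpha$ is $i\mapsto i+1$. If $j$ is prime to $n$, the closure of $\alpha^j$ is the framed knot $T(n,j)$. The rotation through $4\pi$ is a null-homotopic loop in $SO(3)$, and hence
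\begin{equation}\label{order}
\alpha^{2n}=1.
\end{equation}

To apply Theorem \ref{iteration} we need conjugating braids that lie in $P$. We therefore have to control the permutations of braids that centralize or invert a power of $\alpha$.

\begin{lemma}\label{normalize}
Let $m$ be a positive divisor of $n$, and let $\eta=\pm1$. Let $\sigma$ be a permutation of $\Z/n$ such that $\sigma(i+m)=\sigma(i)+\eta m$ for all $i$. Then there is $c\in\Gamma$, with permutation $\sigma$, such that $c\alpha^mc^{-1}=\alpha^{\eta m}$.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the space of pairs $(\w,C)\in S^2\times\mathcal C$ such that $C$ is invariant under $R_\w(2\pi m/n)$. Such a pair defines a loop
$$t\longmapsto R_\w(2\pi mt/n)\,C,\qquad 0\leq t\leq 1,$$
which is based at $C$ and depends continuously on the pair. For $(\z,C_0)$ this loop represents $\alpha^m$, and for $(-\z,C_0)$ it represents $\alpha^{-m}$. Hence a path in $\mathcal W$ from $(\z,C_0)$ to $(\eta\z,C_0)$ projects to a loop $c$ in $\mathcal C$ that conjugates $\alpha^m$ to $\alpha^{\eta m}$. Since $\eta=\pm1$, it does not matter whether we conjugate by $c$ or by $c^{-1}$. It remains to find such a path that carries $e_i$ to $e_{\sigma(i)}$ for every $i$.

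Set $R=R_\z(2\pi m/n)$. The cyclic group generated by $R$ has order $n/m$, and it acts freely on the annulus $S^2\setminus\{\pm\z\}$. Let $\mathcal U$ be the space of ordered $m$-tuples of unit tangent vectors to this annulus whose base points lie in distinct orbits of $R$. It is the complement of finitely many closed submanifolds of codimension two in a connected manifold, so it is path connected. By taking orbits, a path in $\mathcal U$ gives a path of $R$-invariant configurations in $\mathcal C$.

\smallskip
\underline{The case $\eta=1$.} The permutation $\sigma$ permutes the residue classes modulo $m$. So both $(e_0,\dots,e_{m-1})$ and $(e_{\sigma(0)},\dots,e_{\sigma(m-1)})$ lie in $\mathcal U$. Join them by a path, take orbits, and keep the axis $\z$ fixed. For $0\leq i<m$, the vector $e_{i+lm}=R^le_i$ is carried to $R^le_{\sigma(i)}=e_{\sigma(i+lm)}$, as required.

\smallskip
\underline{The case $\eta=-1$.} First rotate the pair $(\z,C_0)$ rigidly through the angle $\pi$, about the axis through the base point of $e_0$. This is a path in $\mathcal W$. It carries $\z$ to $-\z$, and it carries $e_i$ to the west-pointing vector $e_i'$ at longitude $-2\pi i/n$. We have $e'_{i+lm}=R^{-l}e'_i$. Now join $(e_0',\dots,e'_{m-1})$ to $(e_{\sigma(0)},\dots,e_{\sigma(m-1)})$ in $\mathcal U$, take orbits, and keep the axis $-\z$ fixed. The vector $e'_{i+lm}$ is carried to $R^{-l}e_{\sigma(i)}=e_{\sigma(i)-lm}=e_{\sigma(i+lm)}$, as required.
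\end{proof}

\begin{prop}\label{rotations}
Let $n=rs$, $j$ and $j'$ be as in Theorem \ref{main2}. For every $k\geq 2$ the framed knot $T(n,j')$ is obtained from $T(n,j)$, up to framed isotopy, by a $k$-commutator move.
\end{prop}

\begin{proof}
Choose $\varepsilon\in\Z/n$ with $\varepsilon\equiv1\pmod s$ and $\varepsilon\equiv-1\pmod r$. In $\Z/n$ we have
$$\varepsilon^2=1,\qquad \varepsilon j'=j,\qquad \varepsilon r=r,\qquad \varepsilon s=-s.$$
In particular $j'$ is prime to $n$. Let $\sigma$ be the involution $i\mapsto\varepsilon i$. It satisfies the hypothesis of Lemma \ref{normalize} for $(m,\eta)=(r,1)$ and for $(m,\eta)=(s,-1)$. So there are $c,d\in\Gamma$, both with permutation $\sigma$, such that
$$c\alpha^rc^{-1}=\alpha^r\qquad\text{and}\qquad d\alpha^sd^{-1}=\alpha^{-s}.$$
Since $\sigma^2=1$, we have $cd\in P$.

Set $a=\alpha^j$ and $b=c\alpha^{j'}c^{-1}$. The permutation of $b$ is $i\mapsto\varepsilon(\varepsilon i+j')=i+j$, which is that of $a$. Hence $ba^{-1}\in P$. The congruences on $j'$ show that $2n$ divides both $(j'-j)r$ and $(j'+j)s$. By (\ref{order}) we obtain
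$$b^r=c\alpha^{jr}c^{-1}=a^r\qquad\text{and}\qquad b^s=c\alpha^{-js}c^{-1}=(cd)\,a^s\,(cd)^{-1}.$$
Thus Theorem \ref{iteration} applies, and $\alpha^{j'}$ is conjugate to $x\alpha^j$ for some $x\in\gamma_kP$. The claim follows from Lemma \ref{closure}.
\end{proof}

\section{Knots and manifolds that are not separated}
We will use the following standard facts about Seifert fibered spaces \cite{jaco, scott1, scott2}.
\begin{enumerate}
\item[(S1)] Let $j$ be prime to $n$, and consider the fibered solid torus given by the mapping torus of the rotation of a disc through $2\pi j/n$. Its fiber preserving homeomorphism type determines $n$, and it determines $j$ modulo $n$ up to sign.
\item[(S2)] A compact orientable Seifert fibered space whose base orbifold has negative Euler characteristic is irreducible and aspherical, and its boundary is incompressible. If two such spaces are homeomorphic, then they are homeomorphic by a fiber preserving map.
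\item[(S3)] Two closed spaces as in (S2) with isomorphic fundamental groups are homeomorphic.
\end{enumerate}

\subsection{Knots in 3-manifolds with a non-separating sphere}
Let $E(n,j)$ be the exterior of $T(n,j)$. The orbits of the flow
$$(t,y)\longmapsto \big(t+\tau,\ R_\z(2\pi j\tau/n)\,y\big),\qquad \tau\in\R,$$
form a Seifert fibration of $S^1\times S^2$. It has two exceptional fibers, $S^1\times\{\pm\z\}$, and their neighborhoods are the fibered solid tori of (S1) with parameters $(n,\pm j)$. The knot $T(n,j)$ is a regular fiber, and its framing is given by nearby fibers. So $E(n,j)$ fibers over a disc with two cone points of order $n$. This orbifold has Euler characteristic $2/n-1$. From (S1) and (S2) we obtain:

\begin{lemma}\label{distinct}
If $n\geq3$ and $E(n,j)$ is homeomorphic to $E(n,j')$, then $j'\equiv\pm j\pmod n$. \qed
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main2}]
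The first claim follows from Proposition \ref{rotations} and Lemma \ref{moves}. If $j'\equiv j\pmod n$, then $r$ divides $2j$, and so $r\leq2$. If $j'\equiv -j\pmod n$, then $s$ divides $2j$, and so $s\leq 2$. The second claim now follows from Lemma \ref{distinct}.
\end{proof}

\begin{remark}\label{families}
Large families are obtained as follows. Let $n$ be a product of $l\geq2$ distinct odd primes $p_1,\dots,p_l$. For each choice of signs $\delta_1=1$ and $\delta_2,\dots,\delta_l\in\{\pm1\}$, pick an odd integer $j$ with $j\equiv\delta_i\pmod{p_i}$ for all $i$. This gives a set $\mathcal J$ of $2^{l-1}$ integers, no two of which are congruent up to sign modulo $n$. Any two of them satisfy the congruences of Theorem \ref{main2}: let $s$ be the product of the primes at which their signs agree, and let $r=n/s$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $n$ and $\mathcal J$ as in Remark \ref{families}, with $2^{l-1}\geq q$. For $j\in\mathcal J$, let $W_j\subset S^1\times S^2$ be the positive Whitehead double of $T(n,j)$, formed with respect to its framing. This knot is null-homotopic.

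Doubling every strand along the constant framing is a homomorphism $PB_n\to PB_{2n}$, and so it maps $\gamma_kPB_n$ into $\gamma_kPB_{2n}$. We may place the clasp outside the ball in which the move of Proposition \ref{rotations} takes place. Hence, for every $k\geq 2$, any two of the knots $W_j$ are related by isotopies and a $k$-commutator move.

The exterior of $W_j$ is the union of $E(n,j)$ and the exterior of the Whitehead link, glued along a torus that is incompressible on both sides. The first piece is Seifert fibered and the second is hyperbolic. So the exterior is irreducible, and these are the pieces of its torus decomposition. By the uniqueness of that decomposition and Lemma \ref{distinct}, the exteriors of the $W_j$ are pairwise non-homeomorphic.

Now write $M=M'\,\#\,(S^1\times S^2)$. Choose a point $y\in S^1\times S^2$ that lies on none of the $W_j$, and regard $(S^1\times S^2)\setminus\{y\}$ as an open subset of $M$. By general position, the isotopies and the balls used above can be chosen to miss $y$. Therefore Lemma \ref{moves} applies in $M$. It shows that the knots $W_j\subset M$ are $C_\infty$-equivalent and have the same finite type invariants. Finally, the exterior of $W_j$ in $S^1\times S^2$ is the unique prime summand with non-empty boundary of its exterior in $M$. So the exteriors in $M$ are pairwise non-homeomorphic as well.
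\end{proof}

\subsection{Rational homology 3-spheres}
Let $\mu$ and $\lambda$ be the meridian and the framing curve of $T(n,j)$. Let $M_j(u,v)$ be the Dehn filling of $E(n,j)$ along the slope $u\mu+v\lambda$.

\begin{proof}[Proof of Theorem \ref{main3}]
Suppose that $j$ and $j'$ satisfy the congruences of Theorem \ref{main2}. By Proposition \ref{rotations} and Lemma \ref{moves}(3), the manifolds $M_j(u,v)$ and $M_{j'}(u,v)$ are $Y_\infty$-equivalent for every slope. By (C3) they have the same finite type invariants. Choose $n$ and $\mathcal J$ as in Remark \ref{families}, with $2^{l-1}\geq q$. It remains to identify the fillings for suitable slopes.

\smallskip
\underline{Lens spaces.} The torus containing $T(n,j)$ splits $S^1\times S^2$ into two solid tori. Let $\xi$ and $\omega$ be the classes of the factor $S^1$ and of the equator in the homology of this torus. Then $\omega$ is the meridian of both solid tori, and $T(n,j)$ has class $n\xi+j\omega$. The fillings along $\mu\pm\lambda$ change the gluing of the solid tori by the two Dehn twists along $T(n,j)$. The handedness of the twist depends on the sign but not on $j$. For one of the signs, the meridian of the second solid torus becomes
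$$\omega+n(n\xi+j\omega)=n^2\xi+(1+nj)\,\omega,$$
and the resulting manifold is $L(n^2,1+nj)$.

The inverse of $1+nj$ modulo $n^2$ is $1-nj$. By the classification of lens spaces, $L(n^2,1+nj)$ and $L(n^2,1+nj')$ can be homeomorphic only if $1+nj'$ is congruent modulo $n^2$ to $1\pm nj$ or to $-(1\pm nj)$. The second possibility is excluded for $n\geq3$ by reducing modulo $n$. The first says that $j'\equiv\pm j\pmod n$. So the lens spaces given by $j\in\mathcal J$ are pairwise non-homeomorphic, which proves (1). The choice $r=4$, $s=3$, $j=1$, $j'=7$ gives $L(144,13)$ and $L(144,85)$.

\smallskip
\underline{Aspherical manifolds.} In $H_1(E(n,j))$ we have $n\mu=0$, since $n$ meridians bound a punctured sphere. The quotient of this group by $\mu$ is $H_1(S^1\times S^2)=\Z$, where $\lambda$ represents $n$. So $H_1(E(n,j))$ has rank one, and $2\mu+\lambda$ has infinite order in it. Thus $M_j(2,1)$ is a $\Q$-homology 3-sphere.

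The slope $2\mu+\lambda$ meets the fiber $\lambda$ twice. Hence the fibration of $E(n,j)$ extends to $M_j(2,1)$, and the base is a sphere with cone points of orders $n,n,2$. Its Euler characteristic is $2/n-1/2$, which is negative because $n\geq15$. By (S2) the manifold is aspherical. Suppose that $M_j(2,1)$ and $M_{j'}(2,1)$ have isomorphic fundamental groups. By (S3) and (S2) there is a fiber preserving homeomorphism between them. Applying (S1) to an exceptional fiber of order $n$, we get $j'\equiv\pm j\pmod n$. So the groups given by $j\in\mathcal J$ are pairwise non-isomorphic, which proves (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{bn} D. Bar-Natan, \emph{On the Vassiliev knot invariants}, Topology 34 (1995), 423--472.

\bibitem{bl} D. Bar-Natan and R. Lawrence, \emph{A rational surgery formula for the LMO invariant}, Israel J. Math. 140 (2004), 29--60.

\bibitem{ei1} M. Eisermann, \emph{A geometric characterization of Vassiliev invariants}, Trans. Amer. Math. Soc. 355 (2003), 4825--4846.

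\bibitem{ei2} M. Eisermann, \emph{Vassiliev invariants and the Poincar\'e conjecture}, Topology 43 (2004), 1211--1229.

\bibitem{ggp} S. Garoufalidis, M. Goussarov and M. Polyak, \emph{Calculus of clovers and finite type invariants of 3-manifolds}, Geom. Topol. 5 (2001), 75--108.

\bibitem{gous} M. Goussarov, \emph{Finite type invariants and $n$-equivalence of 3-manifolds}, C. R. Acad. Sci. Paris S\'er. I Math. 329 (1999), 517--522.

\bibitem{habiro} K. Habiro, \emph{Claspers and finite type invariants of links}, Geom. Topol. 4 (2000), 1--83.

\bibitem{hempel} J. Hempel, \emph{Some 3-manifold groups with the same finite quotients}, arXiv:1409.3509.

\bibitem{jaco} W. Jaco, \emph{Lectures on three-manifold topology}, CBMS Regional Conference Series in Mathematics 43, Amer. Math. Soc., 1980.

\bibitem{ka98} E. Kalfagianni, \emph{Finite type invariants for knots in 3-manifolds}, Topology 37 (1998), 673--707.

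\bibitem{ka11} E. Kalfagianni, \emph{An intrinsic approach to invariants of framed links in 3-manifolds}, Quantum Topol. 2 (2011), 71--96; arXiv:1001.0174.

\bibitem{khukhro} E. I. Khukhro, \emph{Nilpotent groups and their automorphisms}, de Gruyter, 1993.

\bibitem{kl} P. Kirk and C. Livingston, \emph{Type 1 knot invariants in 3-manifolds}, Pacific J. Math. 183 (1998), 305--331.

\bibitem{lin} X.-S. Lin, \emph{Finite type link invariants of 3-manifolds}, Topology 33 (1994), 45--71.

\bibitem{mass} G. Massuyeau, \emph{Surgery equivalence relations for 3-manifolds}, Winter Braids Lecture Notes 8 (2021).

\bibitem{ohtsuki} T. Ohtsuki (ed.), \emph{Problems on invariants of knots and 3-manifolds}, Geom. Topol. Monogr. 4 (2002), 377--572.

\bibitem{scott1} P. Scott, \emph{The geometries of 3-manifolds}, Bull. London Math. Soc. 15 (1983), 401--487.

\bibitem{scott2} P. Scott, \emph{There are no fake Seifert fibre spaces with infinite $\pi_1$}, Ann. of Math. 117 (1983), 35--70.

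\bibitem{stanford} T. Stanford, \emph{Braid commutators and Vassiliev invariants}, Pacific J. Math. 174 (1996), 269--276.

\bibitem{vasi} V. A. Vassiliev, \emph{Cohomology of knot spaces}, in Theory of singularities and its applications, Adv. Soviet Math. 1, Amer. Math. Soc., 1990, 23--69.

\end{thebibliography}

\end{document}
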